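\documentclass{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ptl}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Sg}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\varphi}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\ind}{\mathcal{I}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetric convex sets in Gauss space]{Stable and isoperimetric symmetric convex sets\\ in Gauss space}
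\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $n\geq3$, the centered ball is the unique minimizer of the Gaussian perimeter among origin-symmetric convex sets of any given Gaussian measure $v\leq1/3$. The admissible range of measures tends to $(0,\sqrt2-1)$ as $n\to\infty$. In this range symmetry and convexity improve the Gaussian isoperimetric inequality by the optimal dimension-free factor $\sqrt2$. We also show that the symmetric stable sets of a certain weighted cylinder over Gauss space are convex or have convex complement. This reduces the dimension-free symmetric isoperimetric problem to convex sets. As a consequence, every symmetric set of measure $1/2$ has perimeter at least $0.5257$; the conjectured infimum is $1/\sqrt\pi=0.5641\ldots$
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\gamma$ be the standard Gaussian measure in $\rr^n$ and $P$ the associated perimeter. We denote by $\var$ and $\Phi$ the one-dimensional Gaussian density and distribution function, and put $G:=\var\circ\Phi^{-1}$. The inequality $P(E)\geq G(\gamma(E))$ of Sudakov--Tsirelson and Borell \cite{st,borell} says that half-spaces have least perimeter for their measure. We call a set $E$ \emph{symmetric} if $E=-E$. The \emph{symmetric isoperimetric problem}, which goes back to Barthe \cite{barthe}, asks for the symmetric sets of least perimeter and given measure. The conjectured answer, see Heilman \cite{heilman}, is a round cylinder $B^d_r\times\rr^{n-d}$ or its complement, with $d$ depending on the measure. For measure $1/2$ the infimum over all dimensions should be $1/\sqrt\pi$, the limiting perimeter of balls; see \cite{odonnell} for the related question on noise stability. In this paper we solve the problem among convex sets, in all dimensions, for a range of measures that does not shrink with the dimension.

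The classical methods do not see the symmetry. Without it, translations destabilize every stationary set other than a half-space. Rosales \cite{rosales} extended this mechanism to cylinders $\Omega\times\rr$ with vertical weight $e^{-ct^2/2}$, where $\Omega$ has Bakry--\'Emery--Ricci curvature at least $c$. He proved that stable sets have totally geodesic boundary, and gave criteria for horizontal half-spaces to be the only minimizers. But translations do not preserve symmetric sets. Moreover, the number that governs even functions in Gauss space is their spectral gap $2$, whereas the curvature is $1$.

Let us recall what is known. Lata{\l}a and Oleszkiewicz \cite{lo} showed that slabs minimize the product of perimeter and inradius among symmetric convex sets. La Manna \cite{lamanna} proved that balls of radius less than $\sqrt{n+1}$ are local minimizers among symmetric sets. Barchiesi and Julin \cite{bj} proved that slabs are the minimizers for measures close to $1$. Heilman \cite{heilman} classified convex minimizers under curvature hypotheses. Recently Milman \cite{milman}, using results of Barchiesi, Cagnetti and Julin \cite{bcj}, solved the problem in the plane. Round cylinders are also the conjectured extremals in Livshyts' version of Ehrhard's inequality for symmetric convex sets \cite{livshyts}.

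Our main result is Theorem~\ref{th:ball}. It provides explicit numbers $v_n$, with $v_n>1/3$ for $n\geq3$ and $v_n\to\sqrt2-1=0.414\ldots$, such that
\[
P(K)\geq P(B_r)\quad\text{whenever $K\subset\rr^n$ is symmetric and convex, and }\gamma(K)=\gamma(B_r)\leq v_n.
\]
Equality holds only for $K=B_r$. In particular, in every dimension, symmetric convex sets satisfy
\begin{equation}
\label{eq:sqrt2}
P(K)\geq\sqrt2\,G(\gamma(K))\qquad\text{if }\gamma(K)<\sqrt2-1,
\end{equation}
and the factor $\sqrt2$ is optimal for each value of the measure. Sharp lower deviation and Faber--Krahn inequalities follow, see Section~\ref{subsec:examples}.

A classification of stationary sets does not suffice for this theorem. Slabs are local minimizers for every measure, and there are non-round convex stationary sets already in the plane \cite{chang}. We first use a forced mean curvature flow to prove that a convex minimizer is smooth and has constant weighted mean curvature $\la$. If $\la>0$ it is round. If $\la\leq0$ we estimate its parallel sets in two ways. The outer ones must exhaust the complement. On the other hand, some parallel set is contracted by mean curvature flow in time exactly $1/2$, and Huisken's monotonicity formula bounds its perimeter from below by the entropy of a sphere. For measures at most $v_n$ these two facts force the perimeter to exceed that of the ball. The second estimate is the convex case of a principle known from the work on entropy and Gaussian width \cite{cimw,kz,zhu}. Parallel hypersurfaces were used to relate symmetric isoperimetry to the Willmore energy by Ros \cite{ros}.

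To pass to arbitrary symmetric sets we work in the setting of \cite{rosales}, with $\Omega$ the Gauss space and $c=2$, which is twice the curvature bound. In Theorem~\ref{th:stable} we prove that a symmetric stable set in this cylinder is convex or has convex complement. It follows that the dimension-free symmetric problem is a problem about convex sets (Theorem~\ref{th:reduction}), and that every symmetric set of measure $v\leq1/2$ satisfies
\[
P(E)\geq\sqrt2\,G\big(v/\sqrt2\big).
\]
For $v=1/2$ this is more than $93\%$ of the conjectured value.

We do not prove the full conjecture. The bound $1/\sqrt\pi$ turns out to be equivalent to the validity of \eqref{eq:sqrt2} up to measure $1/2$, see Remark~\ref{re:half}, and our argument stops at $\sqrt2-1$. We should also mention Viana's classification of isoperimetric regions in real projective spaces \cite{viana}. Its Poincar\'e limit would determine the dimension-free symmetric profile, and so would contain the results of Section~\ref{subsec:general}. We do not use it, because in its arXiv version we could not justify the case $\beta_0=0$ of the lemma that balances the test functions. It would not give Theorem~\ref{th:ball}, since for small measures the convex and the unrestricted problems have different solutions.

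Section~\ref{sec:prelim} collects facts about balls, stationary hypersurfaces and stable sets. The stability theorem is proved in Section~\ref{sec:stable}, and the isoperimetric results in Section~\ref{sec:iso}. The proof of Theorem~\ref{th:ball} is independent of Sections~\ref{subsec:cylinder} and \ref{sec:stable}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Balls and round cylinders}
\label{subsec:balls}

The centered ball $B^d_r\subset\rr^d$ has Gaussian perimeter $\chi_d(r)=c_d\,r^{d-1}e^{-r^2/2}$ and measure $\int_0^r\chi_d$. The same is true of $B^d_r\times\rr^{n-d}$. We write $J_d(v)$ for the perimeter of the ball of measure $v$ in $\rr^d$. The function $\chi_d$ has its maximum at $r_d:=\sqrt{d-1}$, and we set
\[
\La_d:=\frac{\chi_d(r_d)}{\var(0)},\qquad w_d:=\gamma(B^d_{r_d}),\qquad \la_d(r):=(\log\chi_d)'(r)=\frac{d-1}{r}-r.
\]
Note that $\la_d'=-2-\la_d/r$. The number $\La_d$ is the entropy of the sphere $\mathbb S^{d-1}$. By Stone \cite{stone},
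\begin{equation}
\label{eq:stone}
2=\La_1>\La_2=\sqrt{2\pi/e}>\La_3=4/e>\La_4>\cdots,\qquad\La_d\to\sqrt2.
\end{equation}
Extend $\chi_d$ by zero to negative radii. For $d\geq2$, the formula for $\la_d'$ gives
\begin{equation}
\label{eq:clt}
\chi_d(r_d+t)\leq e^{-t^2/2},\qquad \chi_d(r_d+t)\to\pi^{-1/2}e^{-t^2}\ \text{ locally uniformly as }d\to\infty.
\end{equation}
Hence $w_d\to1/2$ and $J_d(v)\to\sqrt2\,G(v)$ for every $v\in(0,1)$.

\begin{lemma}
\label{lem:balls}
Let $d\geq2$ and $0<v<w_d$.
\begin{itemize}
\item[(i)] We have $J_d(v)>J_n(v)$ for every $n>d$. In particular $J_d(v)\geq\sqrt2\,G(v)$.
\item[(ii)] If $z>0$ is defined by $J_d(v)=\La_d\,\var(z)$, then $\La_d\,\big(\Phi(z)-\frac12\big)>\sqrt2\,(w_d-v)$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $T$ by $\gamma(B^n_{T(r)})=\gamma(B^d_r)$. Then $T(r)>r$ and $T'=\chi_d(r)/\chi_n(T)$, so (i) says that $T'>1$ on $(0,r_d)$. As $r\to0$, the function $T'$ is comparable to $r^{d/n-1}$ and tends to infinity. Also $T'(r_d)\geq\La_d/\La_n>1$. If (i) fails, then $T'$ has a minimum in $(0,r_d)$ with value at most $1$. Since $(\log T')'=\la_d(r)-\la_n(T)\,T'$, at that point we have $\la_d(r)=\la_n(T)\,T'$ and $\la_d'(r)\geq\la_n'(T)\,(T')^2$. Therefore
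\[
2+\frac{\la_d(r)}{r}\leq(T')^2\Big(2+\frac{\la_n(T)}{T}\Big)=2\,(T')^2+\frac{\la_d(r)\,T'}{T}.
\]
This is impossible, because $\la_d(r)>0$, $T'\leq1$ and $T>r$.

For (ii), write $\chi_d(r)=\La_d\,\var(z(r))$ with $z(r)>0$ on $(0,r_d)$, so that $\la_d=-zz'$. The function $\la_d^2-2z^2$ vanishes at $r_d$ and has derivative $2\la_d(\la_d'+2)<0$. Thus $\la_d>\sqrt2\,z$, that is, $-z'>\sqrt2$. If $v=\gamma(B^d_r)$, then
\[
w_d-v=\La_d\int_r^{r_d}\var(z(\rho))\,d\rho<\frac{\La_d}{\sqrt2}\int_0^{z(r)}\var.\qedhere
\]
\end{proof}

For $n\geq2$, the threshold in our main theorem is
\begin{equation}
\label{eq:vn}
v_n:=\frac{(1-\La_n/2)+\sqrt2\,w_n}{1+\sqrt2}.
\end{equation}
The values of $w_2,\ldots,w_6$, truncated to three decimals, are $0.393$, $0.427$, $0.442$, $0.450$ and $0.456$. The median of a gamma distribution is less than its mean \cite{chen-rubin}, so $\gamma(B^n_{\sqrt n})>1/2$. For $n\geq7$ this gives
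\[
w_n>\tfrac12-\La_3\,\var(0)\,\big(\sqrt7-\sqrt6\big)>0.384.
\]
Since $1-\La_n/2<0.3$, we conclude from \eqref{eq:stone} that
\begin{equation}
\label{eq:values}
v_n<w_n,\qquad v_2=0.329\ldots,\qquad v_n>\tfrac13\ \text{ for }n\geq3,\qquad v_n\to\sqrt2-1.
\end{equation}

\subsection{Stationary hypersurfaces}
\label{subsec:stationary}

Consider a Euclidean space with a probability density $f(p)$ proportional to $e^{-\ip{Dp,p}/2}$, where $D$ is a constant positive definite matrix. Gauss space is the case $D=\mathrm{Id}$. We denote by $V_f$, $P_f$ and $da_f$ the weighted volume, perimeter and area element.

Let $\Sg$ be a smooth piece of the boundary of a set. We use the \emph{outer} unit normal $N$, the second fundamental form $A:=\nabla N$ and the mean curvature $H:=\tr A$. Thus convex sets have $A\geq0$. The weighted mean curvature is $H_f:=H-\ip{Dp,N}$, and $\Sg$ is \emph{stationary} if $H_f$ is a constant $\la$. The weighted Laplacian, the Jacobi operator and the index form are
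\begin{gather*}
\Delta_f:=\Delta_\Sg-\nabla_{(Dp)^\top},\qquad L:=\Delta_f+|A|^2+\ip{DN,N},\\
\ind(u):=\int_\Sg\big\{|\nabla u|^2-\big(|A|^2+\ip{DN,N}\big)\,u^2\big\}\,da_f.
\end{gather*}
The following identities are standard for $D=\mathrm{Id}$, see \cite{cm,heilman}.

\begin{lemma}
\label{lem:formulas}
Suppose that $H_f=\la$ on $\Sg$. Let $e$ be a constant vector and $\hat D$ the restriction of the quadratic form $D$ to $T\Sg$. Then
\begin{gather}
\Delta_f\ip{p,e}=-\ip{Dp,e}-\la\ip{N,e},\qquad L\ip{N,e}=\ip{N,De},\label{eq:linear}\\
LA=\hat DA+A\hat D+\la A^2.\label{eq:simons}
\end{gather}
\end{lemma}

\begin{proof}
Differentiating $H=\ip{Dp,N}+\la$ and using the Codazzi equations, we get
\begin{align*}
\nabla H&=(DN)^\top+A(Dp)^\top,\\
\nabla^2H&=\hat DA+A\hat D-\ip{DN,N}A+\nabla_{(Dp)^\top}A-\ip{Dp,N}A^2.
\end{align*}
It remains to recall that $\Delta_\Sg p=-HN$, that $\Delta_\Sg N=\nabla H-|A|^2N$, and Simons' identity $\Delta_\Sg A=\nabla^2H+HA^2-|A|^2A$.
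\end{proof}

\subsection{Symmetric stable sets in a weighted cylinder}
\label{subsec:cylinder}

Let $n\geq6$. We endow $M:=\rr^n\times\rr$ with the density
\[
f(x,t):=(2\pi)^{-n/2}e^{-|x|^2/2}\,\pi^{-1/2}e^{-t^2}.
\]
Thus $D=\mathrm{diag}(1,\ldots,1,2)$. We write $\xi:=(0,1)$ and $\iota(x,t):=(-x,t)$. Sets and functions invariant under $\iota$ are called \emph{symmetric} and \emph{even}, respectively.

An open symmetric set $E\subset M$ with $0<V_f(E)<1$ and $P_f(E)<\infty$ is \emph{admissible} if it has the following properties. Let $\Sg$ be the set of points of $\ptl E$ near which $E$ is one side of a smooth embedded hypersurface. We require that $\ptl E=\overline\Sg$, that $\Sg_0:=\ptl E\setminus\Sg$ satisfy $\mathcal H^{n-4}(\Sg_0)=0$, and that
\begin{equation}
\label{eq:growth}
\mathcal H^n(\Sg\cap B_r(p))\leq Cr^n\qquad\text{for }r\leq1,\text{ locally uniformly in }p.
\end{equation}
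Then $M\setminus\overline E$ is admissible too. An admissible set is \emph{stable} if $\Sg$ is stationary and $\ind(u)\geq0$ for every even Lipschitz function $u$ with compact support in $\Sg$ and $\int_\Sg u\,da_f=0$.

\begin{lemma}
\label{lem:existence}
For each $v\in(0,1)$ there is a minimizer of $P_f$ among the symmetric subsets of $M$ of volume $v$. It has a representative which is admissible and stable.
\end{lemma}

\begin{proof}
Existence follows from compactness in $BV_{\rm loc}$ and lower semicontinuity, since $V_f(M)<\infty$. Away from the axis $\{0\}\times\rr$ the quotient $M/\iota$ is a smooth weighted manifold. So the boundary of a minimizer is smooth there, outside a closed set of dimension at most $n-7$, see \cite[Sect.~3.10]{morgan-reg}. The axis has dimension $1<n-4$. To obtain \eqref{eq:growth}, remove $B_r(p)\cup\iota B_r(p)$ from the set and restore the volume, at a cost $O(r^{n+1})$, by a symmetric deformation supported near other regular points. Stationarity and stability follow from the variation formulas, applied to symmetric deformations.
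\end{proof}

We will use the usual cut-off functions, compare \cite{sz,zhu}.

\begin{lemma}
\label{lem:cutoff}
Let $E$ be admissible. Let $q\in L^1(\Sg,da_f)$ be non-negative, with $\int_{\Sg\cap B_r(p)}q\,da_f\leq Cr^{n-2}$ for $r\leq1$, locally uniformly in $p$. Then there are even Lipschitz functions $0\leq\eta_k\leq1$ with compact support in $\Sg$ such that $\eta_k\to1$ pointwise and $\int_\Sg q\,|\nabla\eta_k|^2\,da_f\to0$. This applies in particular to $q=1$.
\end{lemma}

\begin{proof}
Let $\zeta_0$ be a radial $1$-Lipschitz function equal to $1$ on $B_k$ and to $0$ outside $B_{k+1}$. Cover $\Sg_0\cap\overline B_{k+1}$ by a finite symmetric family of balls $B_{\rho_i}(p_i)$, with $p_i\in\Sg_0$ and $\rho_i<1/k$. Let $\zeta_i:=\min\{1,(|p-p_i|/\rho_i-1)_+\}$ and $\eta_k:=\min_{i\geq0}\zeta_i$. Then
\[
\int_\Sg q\,|\nabla\eta_k|^2\,da_f\leq\int_{\Sg\setminus B_k}q\,da_f+C_k\sum_i\rho_i^{n-4},
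\]
and the last term can be made less than $1/k$.
\end{proof}

\section{Main stability result}
\label{sec:stable}

As in \cite{rosales}, the starting point is that $\ip{\xi,N}$ is an eigenfunction of the Jacobi operator. Here the curvature is too small to force $A=0$. Instead, the eigenfunction shows that the spectrum of $L$ lies below $2$, which is the coefficient appearing in \eqref{eq:simons}. The way we then use Simons' identity follows Colding and Minicozzi \cite{cm} and Zhu \cite{zhu}.

\begin{theorem}
\label{th:stable}
Let $E\subset M$ be an admissible stable set. Then $E$ or $M\setminus\overline E$ is convex. Moreover, either $E=E_*\times\rr$ for some $E_*\subset\rr^n$, or $\ip{\xi,N}$ has a constant strict sign on $\Sg$.
\end{theorem}

\begin{proof}
All integrals are over $\Sg$ with respect to $da_f$, unless indicated. Stability has the following consequence.
\begin{itemize}
\item[$(*)$] There are no even, compactly supported Lipschitz functions $u_1,u_2$ with $u_1u_2=0$, $\ind(u_1)<0$ and $\ind(u_2)<0$.
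\end{itemize}
Indeed, $\ind$ would be negative definite on their span, which contains a non-zero function of mean zero. We also note that, if $u$ is locally Lipschitz and $uLu\geq2u^2+g$ weakly, then
\begin{equation}
\label{eq:product}
\ind(\eta u)\leq\int u^2|\nabla\eta|^2-\int\eta^2\,(2u^2+g)
\end{equation}
for every compactly supported Lipschitz function $\eta$. Here $u\Delta_fu$ means $\frac12\Delta_f(u^2)-|\nabla u|^2$.

\emph{Step 1: a spectral bound.} Take $\eta_k$ from Lemma~\ref{lem:cutoff} with $q=1$. The restriction of $\eta_k$ to a non-empty symmetric union of components of $\Sg$ has negative index form for large $k$. By $(*)$, the quotient $\Sg/\iota$ is connected.

The even function $\psi:=\ip{\xi,N}$ satisfies $L\psi=2\psi$ by \eqref{eq:linear}. If it changed sign, then \eqref{eq:product} applied to its positive and negative parts would contradict $(*)$. By the strong maximum principle, either $\psi$ has a strict sign or $\psi\equiv0$. We claim that in both cases
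\begin{equation}
\label{eq:two}
\ind(u)\geq-2\int u^2\qquad\text{for all even, compactly supported Lipschitz functions }u.
\end{equation}
In the first case $\ind(u)+2\int u^2=\int\psi^2|\nabla(u/\psi)|^2$. In the second case $\ptl_t\mathbf 1_E=0$, so that $E=E_*\times\rr$ and $\Sg=\Sg_*\times\rr$. Given an even function $u_*$ with compact support in $\Sg_*$, the function $t\,u_*(x)$ has mean zero, and it can be used in the stability inequality after a symmetric truncation in $t$. As $t$ has variance $1/2$, we obtain
\[
\int_{\Sg_*}\big\{|\nabla u_*|^2-(|A|^2+1)\,u_*^2\big\}\geq-2\int_{\Sg_*}u_*^2
\]
for the Gaussian area of $\Sg_*$. Applying this on each horizontal slice gives \eqref{eq:two}.

Since $\ip{DN,N}\geq1$, inequality \eqref{eq:two} implies $\int|A|^2u^2\leq\int(|\nabla u|^2+u^2)$. The choice $u=\eta_k$ shows that $|A|^2$ is integrable. Multiplying $\eta_k$ by a standard even cut-off function for $B_r(p)\cup\iota B_r(p)$ and using \eqref{eq:growth}, we see that $q=|A|^2$ satisfies the hypotheses of Lemma~\ref{lem:cutoff}. From now on $\eta_k$ is chosen for $q=1+|A|^2$.

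\emph{Step 2: the sign of $A$.} Let $B$ be one of the tensors $A$, $A^+$, $A^-$, where $A=A^++A^-$ is the spectral decomposition with $A^+\geq0\geq A^-$. In each case $B$ is the nearest point projection of $A$ onto a closed convex cone which is invariant under parallel transport. Hence $B$ is locally Lipschitz, $\frac12\nabla|B|^2=\ip{B,\nabla A}$, and $\ip{\nabla B,\nabla A}\geq|\nabla B|^2\geq|\nabla|B||^2$ almost everywhere. Moreover $AB=BA=B^2$. Since $\hat D\geq\mathrm{Id}$, equation \eqref{eq:simons} gives
\begin{equation}
\label{eq:sub}
|B|\,L|B|\geq2|B|^2+g_B,\qquad g_B:=\la\tr B^3+\ip{\nabla B,\nabla A}-|\nabla|B||^2,
\end{equation}
in the weak sense. By \eqref{eq:product} and \eqref{eq:two} we have $\int\eta_k^2\,g_B\leq\int|A|^2|\nabla\eta_k|^2\to0$. So $g_B\geq0$ forces $g_B=0$.

After replacing $E$ by $M\setminus\overline E$ if necessary, we may assume $\la\leq0$. If $\la<0$, the choice $B=A^-$ gives $A\geq0$.

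If $\la=0$, the choice $B=A$ gives $|\nabla A|=|\nabla|A||$. Thus $\nabla A=\omega\otimes A$ on $\{A\neq0\}$ for some $1$-form $\omega$. Where $A$ has rank at least two, the Codazzi equations imply $\omega=0$, and then the Ricci identity gives $\kappa_i\kappa_j(\kappa_i-\kappa_j)=0$ for the principal curvatures. Hence $A$ is semidefinite at every point, that is, $|A^+|\,|A^-|=0$. If neither factor vanished identically, then \eqref{eq:sub} and \eqref{eq:product} would contradict $(*)$. Passing to the complement if necessary, we have again $A\geq0$.

\emph{Step 3: each component $U$ of $E$ is convex.} We use the classical sliding argument of Tietze and Nakajima. Join two points of $U$ by a polygon $p_0p_1\cdots p_m$ in $U$. The projection of $\Sg_0$ along any $2$-plane is a null set in $\rr^{n-1}$. So, after an arbitrarily small translation of the polygon, the closed triangles $p_0p_ip_{i+1}$ miss $\Sg_0$.

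Let a point $p$ run along the polygon, and suppose that there is a first position at which the segment $[p_0,p]$ meets $\ptl U$. This segment lies in $\overline U$ and meets $\ptl U$ only at points of $\Sg$, near which $\overline U$ is convex. The contact set is therefore both open and closed in the segment. This is absurd, since $p_0\in U$. It follows that $\overline U$ is convex. Every point of $\ptl E=\overline\Sg$ is a limit of points outside $\overline E$, so $U$ is the interior of $\overline U$.

\emph{Step 4: $E$ is connected.} For each component $U$, the set $\Sg\cap\ptl U$ is a non-empty union of components of $\Sg$. As $\Sg/\iota$ is connected, either $E$ is connected or $E=U\cup\iota U$, with $U$ and $\iota U$ disjoint. In the latter case take an affine function $h$ which is positive on $U$ and negative on $\iota U$. Then $h-h\circ\iota=\ip{p,e}$ for a horizontal vector $e$, and $\ip{p,e}>0$ on $U$. We integrate the first identity in \eqref{eq:linear} against $\eta_k$ over $\Sg\cap\ptl U$ and apply the divergence theorem in $U$, to get
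\[
\int_{\ptl U}\ip{p,e}\,da_f=-\la\int_{\ptl U}\ip{N,e}\,da_f=\la\int_U\ip{p,e}\,f\,dp\leq0.
\]
So $U$ is the half-space $\{\ip{p,e}>0\}$ and $V_f(E)=1$, a contradiction.
\end{proof}

\section{Isoperimetry for symmetric sets}
\label{sec:iso}

We return to Gauss space, where $D=\mathrm{Id}$ and $H_f=H-\ip{p,N}$. From now on convex sets are closed. For a convex set $K$ we denote by $K_t$ the \emph{parallel set} of points whose signed distance to $\ptl K$, negative inside $K$, is at most $t$.

\subsection{Convex minimizers}
\label{subsec:convex}

A \emph{convex minimizer} is a set of least perimeter among the symmetric convex subsets of $\rr^n$ with a given measure $v\in(0,1)$. Such sets exist, by Blaschke's selection theorem on large balls and the lower semicontinuity of the perimeter. The recession cone of a symmetric convex set is a subspace. So, up to a rotation, a convex minimizer has the form $K\times\rr^{n-d}$, where $1\leq d\leq n$ and $K\subset\rr^d$ is a compact convex minimizer.

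Arbitrary deformations of $K$ need not be convex. We derive the Euler--Lagrange equation from a deformation that is.

\begin{lemma}
\label{lem:regular}
A compact convex minimizer $K\subset\rr^d$, $d\geq2$, has smooth boundary with constant weighted mean curvature.
\end{lemma}

\begin{proof}
Let $v:=\gamma(K)$. Choose smooth symmetric convex bodies $K^j\to K$ with positive principal curvatures and $\gamma(K^j)=v$. Then $P(K^j)\to P(K)$, and $B_{2a}\subset K^j\subset B_b$ for some $a,b>0$ independent of $j$. For $\la\in\rr$, let $K^{j,\la}(\tau)$ be the evolution of $K^j$ with outer normal velocity $\la-H_f$. The bodies $e^{-\tau}K^{j,\la}(\tau)$ move, in the time variable $(1-e^{-2\tau})/2$, with velocity $\la e^\tau-H$. This is mean curvature flow with a spatially constant forcing term. It preserves convexity by the tensor maximum principle, as in \cite{huisken87}, because the forcing only adds a multiple of $A^2$ to the evolution equation of the Weingarten map. It also preserves symmetry.

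We use two kinds of barriers. A ball with center $z$ evolves as a ball with center $e^\tau z$ and radius satisfying $\rho'=\la+\rho-(d-1)/\rho$. A half-space $\{\ip{p,e}\leq h\}$, $|e|=1$, evolves by $h'=\la+h$. Put $\eps:=a/2$, and restrict to $|\la|\leq\eps/T$, where $T>0$ is small depending only on $a$, $b$ and $d$. Then
\[
B_a\subset K^{j,\la}(\tau)\subset B_{2b}\qquad\text{for }\tau\leq T.
\]
By convexity, the radial functions of these bodies have uniformly bounded gradient. They solve a quasilinear equation on $\mathbb S^{d-1}$, which is therefore uniformly parabolic. By the H\"older gradient and Schauder estimates \cite{lieberman}, the flows exist on $[0,T]$, depend continuously on $\la$, and have all derivatives bounded on $[T/2,T]$ independently of $j$ and $\la$.

For $\la=-\eps/T$ every supporting half-space moves inwards, so $\gamma(K^{j,\la}(T))<v$. For $\la=\eps/T$, let $\theta:=\eps/(4b)$ and $p\in K^j$. The ball with center $(1-\theta)p$ and radius $2a\theta$ lies in $K^j$. If $T$ is small, then at time $T$ its radius exceeds $\eps/2$ and its center is within $\eps/2$ of $p$. Hence $K^j$ lies in the interior of $K^{j,\la}(T)$, and $\gamma(K^{j,\la}(T))>v$. We can thus choose $\la_j$ so that $K^j(\tau):=K^{j,\la_j}(\tau)$ has measure $v$ at time $T$.

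The derivative of $P-\la_j\gamma$ along this flow is $-\int(H_f-\la_j)^2\,da_f$. By the minimality of $K$,
\[
\int_0^T\!\!\int_{\ptl K^j(\tau)}(H_f-\la_j)^2\,da_f\,d\tau=P(K^j)-P(K^j(T))\leq P(K^j)-P(K)\to0.
\]
Along a subsequence $\la_j\to\la$, and the flows converge smoothly on $[T/2,T]$ to a fixed smooth body with $H_f=\la$. Finally, $\gamma(K^j(T)\triangle K^j)\leq\int_0^T\!\int|H_f-\la_j|\,da_f\,d\tau\to0$ by the Cauchy--Schwarz inequality. So that body is $K$.
\end{proof}

The next rigidity statement is known, see Guang \cite{guang} for curves and Heilman \cite{heilman} in general. We include a short proof, modelled for $d\geq3$ on \cite{huisken90}.

\begin{lemma}
\label{lem:positive}
A smooth symmetric convex body $K\subset\rr^d$, $d\geq2$, with $H_f=\la>0$ is a centered ball.
\end{lemma}

\begin{proof}
Put $s:=\ip{p,N}>0$, so that $H=s+\la>0$. Suppose first that $d\geq3$. By \eqref{eq:simons} and its trace,
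\[
H\Delta_fA-A\,\Delta_fH=\la\,(HA^2-|A|^2A).
\]
The left side is the weighted divergence of $H^2\nabla(A/H)$. Pairing with $A/H$, we get
\[
\int_{\ptl K}H^2\,|\nabla(A/H)|^2\,da_f+\la\int_{\ptl K}\frac{H\tr A^3-|A|^4}{H}\,da_f=0.
\]
Both integrands are non-negative, because $A\geq0$. So $A/H$ is parallel, and at each point the non-zero principal curvatures coincide. At a point farthest from the origin they are all positive. Hence $\ptl K$ is totally umbilical.

For $d=2$, let $\mathsf L$ and $\mathsf A$ be the Euclidean length and area, and denote averages in arc length by a bar. We have $\bar s=2\mathsf A/\mathsf L$, $\bar s+\la=\overline H=2\pi/\mathsf L$ and $\overline{s^2}+\la\bar s=\overline{sH}=1$. Gage \cite{gage} proved that $\overline{s^2}\leq\mathsf A/\pi$ for symmetric convex curves. This reads $\overline{s^2}\,(\bar s+\la)\leq\bar s\,(\overline{s^2}+\la\bar s)$. So $\overline{s^2}\leq\bar s^{\,2}$, and $s$ is constant.
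\end{proof}

For $\la\leq0$ we replace classification by an estimate. Let
\[
R(\ell):=\int_0^\infty e^{-\ell t-t^2/2}\,dt=\frac{1-\Phi(\ell)}{\var(\ell)},
\]
which is a decreasing function of $\ell$.

\begin{lemma}
\label{lem:entropy}
If $K\subset\rr^d$, $d\geq2$, is a smooth symmetric convex body with $H_f=-\ell$, then
\[
P(K)\geq\La_d\,\var(\ell)\qquad\text{and}\qquad1-\gamma(K)\leq P(K)\,R(\ell).
\]
\end{lemma}

\begin{proof}
Let $\rho$ be the inradius of $K$ and $t>-\rho$. Every point of $\ptl K_t$ has the form $p+tN(p)$, where $p\in\ptl K$ is a nearest point, and there $1+t\kappa_i\geq0$ for all $i$. At such points the map $p\mapsto p+tN$ has Jacobian $\prod(1+t\kappa_i)\leq e^{tH}$, and it multiplies the Gaussian density by $e^{-t\ip{p,N}-t^2/2}$. This gives the Heintze--Karcher estimate, compare \cite{morgan-density},
\begin{equation}
\label{eq:hk}
P(K_t)\leq P(K)\,e^{-\ell t-t^2/2}.
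\end{equation}
Integration over $t>0$ proves the second inequality. The right side of \eqref{eq:hk} is at most $P(K)\,e^{\ell^2/2}$. So the first inequality follows if we find $t$ with $P(K_t)\geq\La_d\,\var(0)$.

Let $C$ be a smooth symmetric convex body with positive principal curvatures. By the theorems of Gage--Hamilton \cite{gh} and Huisken \cite{huisken84}, its mean curvature flow $C(\tau)$ contracts to a point at a finite time $\mathsf T(C)$, and converges smoothly to a round ball after rescaling. By symmetry the point is the origin. Huisken's monotonicity formula \cite{huisken90} says that
\[
\big(4\pi(\mathsf T-\tau)\big)^{-(d-1)/2}\int_{\ptl C(\tau)}e^{-|p|^2/(4(\mathsf T-\tau))}\,d\mathcal H^{d-1}
\]
is non-increasing in $\tau$. Its limit as $\tau\to\mathsf T$ is $\La_d$. When $\mathsf T(C)=1/2$, its initial value is $P(C)/\var(0)$. Thus
\begin{equation}
\label{eq:half}
\mathsf T(C)=\tfrac12\quad\Longrightarrow\quad P(C)\geq\La_d\,\var(0).
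\end{equation}

The function $\mathsf T$ is monotone under inclusion and homogeneous of degree two, so it is continuous for the Hausdorff distance. It is large when $C$ contains a large ball. It is small when the Lebesgue measure $|C|$ is small, because $\frac{d}{d\tau}|C(\tau)|=-\int H\leq-c\,|C(\tau)|^{(d-2)/d}$ by Minkowski's inequality, with $c=c(d)>0$.

Let $K_t^\delta$ be obtained by averaging the support function of $K_t$ against a smooth approximate identity on $SO(d)$ and adding $\delta>0$. These bodies are smooth, symmetric and positively curved. They depend continuously on $t$, and converge to $K_t$ as $\delta\to0$, locally uniformly in $t>-\rho$. Fix $t_0$ close to $-\rho$ and $t_1$ large. For all small $\delta$ we have $\mathsf T(K^\delta_{t_0})<1/2<\mathsf T(K^\delta_{t_1})$, so $\mathsf T(K^\delta_{t_\delta})=1/2$ for some $t_\delta\in[t_0,t_1]$. We apply \eqref{eq:half}, let $\delta\to0$ along a sequence for which $t_\delta$ converges, and use the continuity of $P$ on convex bodies.
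\end{proof}

\begin{proposition}
\label{prop:dichotomy}
Let $K$ be a convex minimizer of measure $v$ in $\rr^n$, $n\geq2$. Then either $K$ is a centered ball and $v<w_n$, or there is $\ell\geq0$ such that
\begin{equation}
\label{eq:alternative}
P(K)\geq\La_n\,\var(\ell)\qquad\text{and}\qquad1-v\leq P(K)\,R(\ell).
\end{equation}
\end{proposition}

\begin{proof}
Write $K=K'\times\rr^{n-d}$ with $K'$ compact. If $d=1$, then $K'=[-\ell,\ell]$, $P(K)=2\var(\ell)$ and $1-v=P(K)R(\ell)$, so \eqref{eq:alternative} holds. If $d\geq2$, then $\ptl K'$ is smooth with $H_f=\la$ by Lemma~\ref{lem:regular}. When $\la\leq0$ we apply Lemma~\ref{lem:entropy} and \eqref{eq:stone}. When $\la>0$, Lemma~\ref{lem:positive} gives $K'=B^d_r$ with $\la_d(r)>0$, that is, $v<w_d$. Then $d=n$, by minimality and Lemma~\ref{lem:balls}~(i).
\end{proof}

\subsection{Uniqueness of balls}
\label{subsec:unique}

We can now prove the main theorem. Recall the values of $v_n$ from \eqref{eq:vn} and \eqref{eq:values}.

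\begin{theorem}
\label{th:ball}
Let $n\geq2$, and let $K\subset\rr^n$ be a symmetric convex set with $0<\gamma(K)\leq v_n$. For $n\geq3$ this covers all measures up to $1/3$. If $B$ is the centered ball with $\gamma(B)=\gamma(K)$, then
\[
P(K)\geq P(B),
\]
with equality if and only if $K=B$.
\end{theorem}

\begin{proof}
It suffices to show that every convex minimizer $K$ of measure $v\leq v_n$ is a centered ball. Otherwise \eqref{eq:alternative} holds for some $\ell\geq0$. As $v<w_n$, we can write $J_n(v)=\La_n\var(z)$ with $z>0$. By minimality,
\[
\La_n\,\var(\ell)\leq P(K)\leq J_n(v)=\La_n\,\var(z),
\]
so that $\ell\geq z$. Since $R$ is decreasing, Lemma~\ref{lem:balls}~(ii) gives
\[
1-v\leq P(K)\,R(\ell)\leq\La_n\,\var(z)\,R(z)=\La_n\,\big(1-\Phi(z)\big)<\frac{\La_n}{2}-\sqrt2\,(w_n-v).
\]
This says that $v>v_n$, a contradiction.
\end{proof}

\begin{corollary}
\label{cor:sqrt2}
For every $v\in(0,\sqrt2-1)$, the infimum of $P(K)$ over all dimensions and all symmetric convex sets of measure $v$ equals $\sqrt2\,G(v)$.
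\end{corollary}

\begin{proof}
Let $K\subset\rr^n$ be such a set. For large $m$ we have $v\leq v_m$, so $P(K)=P(K\times\rr^{m-n})\geq J_m(v)$. Moreover $J_m(v)\to\sqrt2\,G(v)$, and $J_m(v)$ is attained by a ball.
\end{proof}

\subsection{Arbitrary symmetric sets}
\label{subsec:general}

Let $I(v)$ be the infimum of $P(E)$ over all dimensions and all symmetric Borel sets of measure $v$. Let $I^c(v)$ be the same infimum over symmetric convex sets.

\begin{theorem}
\label{th:reduction}
For every $v\in(0,1)$ we have $I(v)=\min\{I^c(v),I^c(1-v)\}$.
\end{theorem}

\begin{proof}
The inequality $\leq$ is clear. Let $E_*\subset\rr^n$ be symmetric with measure $v$. After adding Euclidean factors we may assume $n\geq6$. The set $E_*\times\rr\subset M$ has weighted volume $v$ and weighted perimeter $P(E_*)$. By Lemma~\ref{lem:existence} and Theorem~\ref{th:stable}, there is a symmetric convex set $C\subset M$ with $v':=V_f(C)\in\{v,1-v\}$ and $P_f(C)\leq P(E_*)$. We must show that $I^c(v')\leq P_f(C)$. This is immediate if $C=C_*\times\rr$.

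Otherwise, after a reflection in $t$, we have $\ip{\xi,N}>0$. Then $C-t\xi\subset C$ for $t>0$, and $V_f(C+a\xi)$ is strictly increasing in $a$. The sets
\[
K_{j,a}:=\big\{(x,y)\in\rr^n\times\rr^j:\ (x,|y|-r_j)\in C+a\xi\big\}
\]
are therefore symmetric and convex. In polar coordinates for $y$, their Gaussian measure and perimeter are the volume and perimeter of $C$ for the density $(2\pi)^{-n/2}e^{-|x|^2/2}\chi_j(r_j+a+t)$. By \eqref{eq:clt} we have $\gamma(K_{j,a})\to V_f(C+a\xi)$, so we can choose $a_j\to0$ with $\gamma(K_{j,a_j})=v'$ for large $j$. The boundary of a convex set has polynomial area growth. Hence \eqref{eq:clt} and dominated convergence give $P(K_{j,a_j})\to P_f(C)$.
\end{proof}

\begin{corollary}
\label{cor:general}
Let $E\subset\rr^n$ be a symmetric Borel set and $u:=\min\{\gamma(E),1-\gamma(E)\}>0$. Then
\[
P(E)\geq\sqrt2\,G\big(u/\sqrt2\big).
\]
In particular, $0.5257\leq I(1/2)\leq1/\sqrt\pi=0.5641\ldots$
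\end{corollary}

\begin{proof}
By Theorem~\ref{th:reduction} it suffices to treat a convex minimizer $K$ of measure $v\in\{u,1-u\}$, in any dimension $n\geq2$. If $K$ is a ball with $v<w_n$, then $P(K)\geq\sqrt2\,G(u)\geq\sqrt2\,G(u/\sqrt2)$ by Lemma~\ref{lem:balls}~(i). Otherwise \eqref{eq:alternative} holds. Put $c:=P(K)/\var(\ell)\geq\sqrt2$. Then $u/c\leq(1-v)/c\leq1-\Phi(\ell)\leq1/2$. The function $G$ is concave, vanishes at $0$ and increases on $[0,1/2]$. Hence
\[
P(K)=c\,G\big(1-\Phi(\ell)\big)\geq c\,G(u/c)\geq\sqrt2\,G\big(u/\sqrt2\big).
\]
The upper bound for $I(1/2)$ is the limit of $J_n(1/2)$.
\end{proof}

\begin{remark}
\label{re:half}
The equality $I(1/2)=1/\sqrt\pi$ holds if and only if Corollary~\ref{cor:sqrt2} extends to all $v\leq1/2$. Indeed, $I(1/2)=I^c(1/2)$ by Theorem~\ref{th:reduction}. On the other hand, Ehrhard's inequality \cite{ehrhard} says that $t\mapsto\Phi^{-1}(\gamma(K_t))$ is concave for convex $K$. Its derivative is $P(K_t)/G(\gamma(K_t))$, so $I^c/G$ is non-increasing. We have shown that this quotient equals $\sqrt2$ on $(0,\sqrt2-1)$. Our method does not decide whether it remains constant up to $1/2$.
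\end{remark}

\subsection{Examples}
\label{subsec:examples}

We finish with two sharp inequalities that follow from Theorem~\ref{th:ball}.

\begin{example}[Lower deviations of norms]
Let $F$ be an even, convex, $1$-Lipschitz function on $\rr^n$, and suppose that $v:=\gamma(F\leq m)=\gamma(B_r)\in(0,v_n]$. Then, for $0\leq t\leq r$,
\[
\gamma(F\leq m-t)\leq\gamma(B_{r-t})\leq\Phi\big(\Phi^{-1}(v)-\sqrt2\,t\big).
\]
The first inequality is an equality for $F(x)=|x|$. To prove it, let $K:=\{F\leq m\}$, so that $\{F\leq m-t\}\subset K_{-t}$. As long as it is positive, the function $g(t):=\gamma(K_{-t})$ satisfies $g'=-P(K_{-t})\leq-J_n(g)$, while $\gamma(B_{r-t})$ solves the corresponding equation. The second inequality follows in the same way from $J_n\geq\sqrt2\,G$. The usual Gaussian isoperimetric inequality gives $t$ in place of $\sqrt2\,t$.
\end{example}

\begin{example}[A Faber--Krahn inequality]
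Among the symmetric convex bodies of $\rr^n$ with given measure $v\leq v_n$, the centered ball minimizes the first Dirichlet eigenvalue of the Ornstein--Uhlenbeck operator. Indeed, the first eigenfunction of such a body is even, because the eigenvalue is simple, and it is log-concave \cite{cfls}. So Theorem~\ref{th:ball} applies to all its superlevel sets. The P\'olya--Szeg\H{o} argument by the coarea formula uses the isoperimetric inequality only for these sets. It shows that the radially decreasing function with the same Gaussian distribution has no larger Dirichlet energy.
\end{example}

\end{document}
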